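\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{DRproperty}{Integrality and Congruence Property}
\newtheorem*{Fitproperty}{Fitting Ideal Property}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Nm}{\mathrm{N}}

\begin{document}
\title[Common factors of partial zeta function values]{Common factors of partial zeta function values for almost all cyclotomic extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be any totally real number field. We ask which primes divide the numerators of all of the partial zeta function values of $k(\mu_N)/k$. At each negative integer, we show that no odd prime does so, for a set of $N$ of density one. At $0$, we show that a given odd prime almost never does so. We also show that for almost all $N$, and for all odd primes $p$ at once, the values at $0$ have no common factor $p$ in any layer $k(\mu_{p^rN})/k$ with $r\geq 1$. This is a weak form of the Ferrero--Washington theorem that holds over every totally real field.
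\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

This article concerns the primes that divide every one of the partial zeta function values of a cyclotomic extension of a totally real field.

The partial zeta functions of an Abelian extension of a totally real field $k$ take rational values at the non-positive integers \cite{Si}. Their denominators were bounded by Deligne and Ribet \cite{DR} and by Cassou-Nogu\`es \cite{CN}. Pursuing a question of Hayes, Smith \cite{Sm} gave criteria for a prime to cancel from the expected denominator of the values at $0$. We take up the next question: when does a prime divide all of the numerators?

One expects this to be rare, but that is hard to prove. In the tower $k(\mu_{p^r})/k$, the analytic form of Iwasawa's conjecture $\mu=0$ says that for large $r$, no odd component of the Stickelberger element is divisible by $p$. Ferrero and Washington \cite{FW} proved this for $k$ Abelian over $\Q$, and it is open for general $k$. The analogous problem for modular symbols is also open in general; see \cite{HY} for recent progress.

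Two methods are available over an arbitrary totally real field. Modular forms produce quadratic characters of $k$ whose $L$-values are prime to $p$; see \cite{Na} and, for recent work, \cite{Ho}. Kolyvagin's method \cite{Ko}, \cite{Ku} produces specially chosen conductors at which a Stickelberger element is nonzero modulo $p$. Neither treats a typical conductor. Indivisibility does not pass formally from a conductor to its multiples, because each new prime brings an Euler factor that may be a zero divisor modulo $p$, and a typical integer has many such prime factors.

We now state our results. Fix a totally real field $k$. For a positive integer $N$ and $a$ in $(\Z/N\Z)^\times$, set
\begin{equation*}
 \zeta(s;a,N)=\sum_{\Nm\mathfrak a\equiv a\ (\mathrm{mod}\ N)}\Nm\mathfrak a^{-s},
\end{equation*}
the sum being over integral ideals of $k$. The sums that are not empty are the $S$-imprimitive partial zeta functions of $k(\mu_N)/k$, where $S$ is the set of places dividing $N\infty$. They are the coefficients of the equivariant $L$-function $\theta_N(s)=\theta_{k(\mu_N)/k,S}(s)$.

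\begin{definition}
Let $n\geq 0$. A prime $p$ \textbf{divides} $\theta_N(-n)$ if $\zeta(-n;a,N)$ is in $p\Z_{(p)}$ for every $a$. A statement holds for \textbf{almost all} $N$ if it holds on a set of natural density $1$.
\end{definition}

\begin{theorem}\label{T:main}
Let $k$ be a totally real field and let $n\geq 1$. For almost all $N$, no odd prime divides $\theta_N(-n)$.
\end{theorem}

\begin{theorem}\label{T:zero}
Let $k$ be a totally real field.
\begin{enumerate}
 \item[(i)] Almost all $N$ have the following property: for every odd prime $p$ and every $r\geq 1$, the prime $p$ does not divide $\theta_{p^rN}(0)$.
 \item[(ii)] Fix an odd prime $p$. For almost all $N$, the prime $p$ does not divide $\theta_N(0)$.
\end{enumerate}
\end{theorem}

Each $\zeta(s;a,N)$ is a sum of zeta functions of narrow ray classes modulo $N$. Both theorems therefore hold as well with the narrow ray class field in place of the cyclotomic extension.

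\begin{remark}
These results do not prove Iwasawa's conjecture. That conjecture concerns every odd component at every tame level, while Theorem \ref{T:zero} provides one component at almost every tame level. Nor have we been able to prove Theorem \ref{T:main} for $n=0$; see the remark at the end of Section \ref{S:typical}. We exclude the prime $2$, at which the values have additional divisibility properties \cite{DR}.
\end{remark}

We use two known properties of partial zeta functions. The first is due to Deligne and Ribet \cite{DR} and Cassou-Nogu\`es \cite{CN}. Write $w_j(K)$ for the order of $H^0(K,\Q/\Z(j))$.

\begin{DRproperty}
For $n\geq 0$, the number $w_{n+1}(k(\mu_M))\,\zeta(-n;a,M)$ is an integer. If $c$ is the norm of an integral ideal of $k$ prime to $Mp$, then
\begin{equation*}
 \delta_n(a)=\zeta(-n;a,M)-c^{n+1}\zeta(-n;ac^{-1},M)
\end{equation*}
is in $\Z_{(p)}$. If moreover $p\mid M$, then $\delta_n(a)\equiv a^n\delta_0(a)\pmod p$.
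\end{DRproperty}

The second, stated in Section \ref{S:sophisticated}, is a refinement of the Brumer--Stark conjecture. It follows from the work of Dasgupta and Kakde \cite{DK} and of Bullach, Burns, Daoud and Seo \cite{BBDS}.

Our plan is to let some prime factors of $N$ compensate for the Euler factors at the others. The prime factors congruent to $1$ modulo $p$ provide a large $p$-group $P$. A product of Euler factors stays nonzero in $\overline{\F}_p[P]$ when the corresponding Frobenius elements are sufficiently independent. Section \ref{S:simple} carries this out when an $L$-value prime to $p$ is available to start from, and Section \ref{S:sophisticated} removes that assumption. Section \ref{S:typical} establishes the required independence for almost all $N$, with enough uniformity in $p$ to treat all primes together. Examples appear in Section \ref{S:examples}.

The choice of auxiliary primes in Section \ref{S:sophisticated} follows Kolyvagin \cite{Ko} and Mazur and Rubin \cite{MR}. The computation of a leading term by a Bockstein map is standard \cite{Ne}. Twists of $p$-power order at many tame primes are also the basis of the horizontal $p$-adic $L$-functions of Kriz and Nordentoft \cite{KN}; see also \cite{HI}. The independence of residue symbols among the prime factors of a typical integer is familiar from the study of $4$-ranks of class groups \cite{FK}.

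\section{The simple case: a unit $L$-value}\label{S:simple}

Let $d$ and $\Delta$ be the degree and discriminant of $k$. Let $\tilde k$ be the Galois closure of $k$, and set $D=[\tilde k:\Q]$. The letter $p$ always denotes an odd prime. We fix embeddings of $\overline\Q$ into $\mathbb C$ and into each $\overline\Q_p$. The term \emph{$p$-unit}, and congruences between algebraic numbers, refer to the latter embedding. We write $\omega$ for the Teichm\"uller character modulo $p$ and $\varphi$ for Euler's function. Dirichlet characters are identified with Galois characters through arithmetic Frobenius elements.

If $\psi$ is a homomorphism from $(\Z/M\Z)^\times$ to the units of a commutative $\Q$-algebra, set
\begin{equation*}
 L_M(-n,\psi)=\sum_a\zeta(-n;a,M)\,\psi(a).
\end{equation*}
This is unchanged when $M$ is multiplied by one of its prime factors. For a prime $q\nmid M$, we have
\begin{equation}\label{E:euler}
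 L_{Mq}(-n,\psi)=L_M(-n,\psi)\,E_q\bigl(\psi(q)q^n\bigr),\qquad E_q(t)=\prod_{\mathfrak q\mid q}\bigl(1-t^{f_{\mathfrak q}}\bigr).
\end{equation}
The residue degrees $f_{\mathfrak q}$ divide $D$. The polynomial $E_q$ has degree at most $d$ and constant term $1$.

\begin{definition}
A \textbf{test pair} for $(N,p)$ consists of
\begin{enumerate}
 \item[(i)] a nontrivial character $\phi$, of order prime to $p$, modulo a prime $m$ with $m\mid N$ and $m\nmid p\Delta$;
 \item[(ii)] a homomorphism $\Psi$ from $(\Z/N\Z)^\times$ to a finite Abelian $p$-group $P$.
\end{enumerate}
We write $\mathcal O=\Z_p[\phi]$, an unramified extension of $\Z_p$.
\end{definition}

\begin{lemma}\label{L:congruence}
Let $(\phi,\Psi)$ be a test pair for $(M,p)$. Then $L_M(-n,\phi\Psi)$ is in $\mathcal O[P]$. If $p\mid M$, then so is $L_M(0,\phi\omega^n\Psi)$, and
\begin{equation*}
 L_M(-n,\phi\Psi)\equiv L_M(0,\phi\omega^n\Psi)\pmod{p\mathcal O[P]}.
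\end{equation*}
\end{lemma}

\begin{proof}
The restriction of $\phi\omega^{n+1}$ to $G_k$ is ramified above $m$, so it is nontrivial. We may therefore choose an ideal norm $c$ prime to $Mp$ with $\phi(c)c^{n+1}\not\equiv1$. Then
\begin{equation*}
 \sum_a\delta_n(a)\,\phi\Psi(a)=\bigl(1-c^{n+1}\phi\Psi(c)\bigr)L_M(-n,\phi\Psi),
\end{equation*}
and the first factor on the right is a unit in the local ring $\mathcal O[P]$. When $p\mid M$, the same identity holds for $\delta_0$ and $\phi\omega^n\Psi$. The two left sides are congruent modulo $p$, and so are the two unit factors.
\end{proof}

\begin{definition}
A test pair $(\phi,\Psi)$ for $(N,p)$ is a \textbf{witness} for $(N,p,n)$ if $L_N(-n,\phi\Psi)$ is not in $p\mathcal O[P]$.
\end{definition}

If a witness exists, then $p$ does not divide $\theta_N(-n)$. We will prove both main theorems by producing witnesses.

\begin{definition}
Let $Z$ and $V$ be disjoint finite sets of primes, those in $V$ being congruent to $1$ modulo $p$. We say $V$ \textbf{separates $Z$ to height $h$} if no integer $\prod_{q\in Z}q^{c_q}>1$ with $0\leq c_q\leq h$ is a $p$th power modulo every prime in $V$.
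\end{definition}

\begin{proposition}\label{P:simple}
Let $\phi$ and $m$ be as in the definition of a test pair for $(N,p)$, and assume that $L_m(-n,\phi)$ is a $p$-unit. Let $Z$ be the set of primes $q\neq m$ dividing $N$ for which $(\phi(q)q^n)^D\equiv1$. Assume that some set $V$ of prime factors of $N$, not containing $m$, separates $Z$ to height $d$. Then $(N,p,n)$ has a witness.
\end{proposition}

\begin{proof}
Let $\Psi$ be the natural map to $P=\prod_{v\in V}\F_v^\times/\F_v^{\times p}$, and set $M=m\prod_{v\in V}v$. By \eqref{E:euler},
\begin{equation*}
 L_N(-n,\phi\Psi)=L_M(-n,\phi\Psi)\prod_{q\mid N,\ q\nmid M}E_q\bigl(\phi(q)q^n\Psi(q)\bigr).
\end{equation*}
An element of $\mathcal O[P]$ is a unit if its augmentation is a unit. Since $V$ is disjoint from $Z$, the first factor is a unit. So are the factors with $q\notin Z$. Now expand the product over $q$ in $Z$. By the separation hypothesis, only the constant terms contribute to the coefficient of the identity of $P$. That coefficient is $1$, so the product is nonzero modulo $p$.
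\end{proof}

Unit $L$-values are plentiful when $p$ is large compared with $m$. Let $m\geq7$ be a prime with $m>n+1$ and $m\nmid\Delta$. Let $\Phi_m$ be the set of nontrivial characters $\phi$ modulo $m$ with $\phi(-1)=(-1)^{n+1}$. Let $\mathcal P(m)$ be the set of odd primes $p$ for which either $p$ divides $w_{n+1}(k)\,m(m-1)$, or $L_m(-n,\phi)$ fails to be a $p$-unit for more than half of the $\phi$ in $\Phi_m$. We write $\ord_m(q)$ for the order of $q$ modulo $m$.

\begin{proposition}\label{P:size}
There is a constant $C=C(k,n)$ such that the product of the primes in $\mathcal P(m)$ is at most $m^C$. If $m\mid N$, $p\notin\mathcal P(m)$, and $(N,p,n)$ has no witness, then
\begin{equation}\label{E:cover}
 \sum_{\substack{q\mid N,\ q\neq m\\ q^{nD(m-1)}\equiv1\ (\mathrm{mod}\ p)}}\frac1{\ord_m(q)}\geq\frac1{6D}.
\end{equation}
\end{proposition}

\begin{proof}
The extension $k(\mu_m)/k$ is totally ramified above $m$, and $m$ is unramified in $k$ and prime to $n+1$. It follows that $w_{n+1}(k(\mu_m))$ divides $w=m\,w_{n+1}(k)$. Thus the numbers $wL_m(-n,\phi)$ are algebraic integers. For $\phi$ in $\Phi_m$, the functional equation shows that they are nonzero and bounded by $m^{C'}$, where $C'$ depends only on $k$ and $n$. Their product $\Pi$ is therefore a nonzero rational integer with $|\Pi|\leq m^{C'|\Phi_m|}$.

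If $p\nmid w(m-1)$, the factors of $\Pi$ lie in an unramified extension of $\Q_p$. If such a prime is in $\mathcal P(m)$, its exponent in $\Pi$ is thus at least $|\Phi_m|/2$. This proves the first assertion.

For the second, note that $p\nmid m(m-1)$, so each $\phi$ in $\Phi_m$ forms a test pair with the trivial $\Psi$. None of the numbers $L_N(-n,\phi)$ is then a $p$-unit. By \eqref{E:euler}, at least half of the $\phi$ in $\Phi_m$ satisfy $(\phi(q)q^n)^D\equiv1$ for some prime $q\neq m$ dividing $N$. For a given $q$, this congruence forces $q^{nD(m-1)}\equiv1\pmod p$. It also determines $\phi(q^D)$, so it holds for at most $(m-1)D/\ord_m(q)$ characters. Since $|\Phi_m|\geq(m-1)/3$, we obtain \eqref{E:cover}.
\end{proof}

\section{The sophisticated case: an arbitrary prime}\label{S:sophisticated}

For a given $p$, we do not know that any suitable $L_m(-n,\phi)$ is a $p$-unit. This section provides a substitute for Proposition \ref{P:simple} that needs no such assumption.

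Write $G_{k,M}$ for the Galois group of the maximal extension of $k$ unramified outside $M\infty$, and set $G_M=G_{\Q,M}$. If $\eta$ is a Galois character with values in $R^\times$, write $R(\eta)$ for the corresponding module of rank one.

\begin{Fitproperty}
Suppose $p\mid M$. Let $\chi$ be an odd character modulo $M$, of order prime to $p$, such that $\chi\omega$ is nontrivial on $G_k$. Let $\Psi$ be a homomorphism from $(\Z/M\Z)^\times$ to a finite Abelian $p$-group $P$, and let $\F$ be a finite field of characteristic $p$ containing the reductions of the values of $\chi$. Then the image of $L_M(0,\chi\Psi)$ in $\F[P]$ generates the Fitting ideal of $H^2\bigl(G_{k,M},\F[P](\chi\omega\Psi)\bigr)$.
\end{Fitproperty}

This is a special case of the minus part of the equivariant Tamagawa number conjecture for $K=k(\mu_M)$ over $k$, which is deduced from \cite{DK} in \cite[Theorem B]{BBDS}. Indeed, by \cite[Theorem 1.5]{BKS}, that conjecture implies that the smoothed Stickelberger element generates the Fitting ideal of the minus part of the correspondingly modified group $H^2(\mathcal O_K[1/M],\Z_p(1))$. Because $\chi\omega$ is nontrivial on $G_k$, the smoothing can be chosen to have no effect on the relevant component. Finally, both $H^2$ and Fitting ideals commute with change of coefficient ring.

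For the rest of this section, fix $p$ and $n\geq0$. Set $D'=D(p-1)$, and fix $e$ with $p^e>d$.

\begin{definition}
A prime $m\nmid p\Delta$ is \textbf{admissible} if $m\not\equiv1\pmod p$ and $v^{2D'}\not\equiv1\pmod m$ for every prime $v$ dividing $p\Delta$.
\end{definition}

Every sufficiently large prime $m\not\equiv1\pmod p$ is admissible. Fix an admissible $m$. Let $\phi$ be a faithful character modulo $m$ if $n$ is even, and the square of one if $n$ is odd. Then $\chi=\phi\omega^n$ is odd and has order prime to $p$. Set
\begin{equation*}
 \mathcal Z=\{\,q\neq m\text{ prime}\mid\phi(q)^{D'}=1\,\}.
\end{equation*}
This set occupies at most $2D'$ residue classes modulo $m$, and it contains no divisor of $M_0=mp\Delta$.

\begin{theorem}\label{T:sophisticated}
Set $F=\tilde k(\mu_{mp^e})$. There is a finite Galois extension $F'/\Q$ containing $F$ with the following property. Let $N$ be a multiple of $m$, and let $Z$ be the set of its prime factors in $\mathcal Z$. Assume that
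\begin{enumerate}
 \item[(i)] $N$ has distinct prime factors $q_g\nmid M_0$, one for each $g$ in $\Gal(F'/F)$, such that $g$ is a Frobenius element of $q_g$ in $F'/\Q$;
 \item[(ii)] $Z$ is separated to height $p-1$ by a set $V$ of prime factors of $N$, each congruent to $1$ modulo $p^e$ and prime to $M_0$.
\end{enumerate}
Then $(N,p,n)$ has a witness.
\end{theorem}

We begin by constructing $F'$. Let $W$ be the permutation representation of $G_\Q$ on the embeddings of $k$, with coefficients in a finite field $\F$ of characteristic $p$, twisted by $\chi\omega$. We take $\F$ large enough that the composition factors of $W$ are absolutely irreducible. For a subquotient $U$ of $W$, set $U'=\Hom(U,\F(\omega))$, and write $\langle\ ,\ \rangle$ for the pairing between $U$ and $U'$. We use two facts about these modules:
\begin{itemize}
 \item Complex conjugation acts by $1$ on $U$ and by $-1$ on $U'$.
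 \item The absolute Galois group of $\tilde k(\mu_p)$ acts by the scalar $\phi$ on $U$ and by $\phi^{-1}$ on $U'$. This group contains every $D'$th power in $G_\Q$ and the inertia groups at $m$.
\end{itemize}
By the second fact, $H^0(\Q_v,U)$ and $H^0(\Q_v,U')$ vanish for each prime $v\notin\mathcal Z$, including $v=m$. Local duality and the local Euler characteristic formula then give
\begin{equation}\label{E:local}
 H^2(\Q_v,U)=0\quad(v\notin\mathcal Z),\qquad H^1(\Q_v,U)=0\quad(v\notin\mathcal Z,\ v\neq p).
\end{equation}
By the first fact and the global Euler characteristic formula,
\begin{equation}\label{E:global}
 \dim H^1(G_M,U)=\dim H^2(G_M,U)\quad\text{whenever }M_0\mid M.
\end{equation}
(See \cite{NSW} for these theorems and for Poitou--Tate duality.)

Set $\mathcal S_U=H^1(G_{M_0},U)$. Let $\mathcal S_U'$ be the group of classes in $H^1(G_{M_0},U')$ that are locally trivial at all primes dividing $M_0$. By \eqref{E:local} and Poitou--Tate duality, $\mathcal S_U'$ is dual to $H^2(G_{M_0},U)$. Hence $\mathcal S_U$ and $\mathcal S_U'$ have the same dimension.

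The classes in these groups restrict to homomorphisms on $G_F$. Let $F'$ be the fixed field of the common kernel of these homomorphisms, as $U$ runs through the composition factors of $W$. It is Galois over $\Q$ and unramified at the primes not dividing $M_0$.

\begin{lemma}\label{L:forms}
Let $U$ be a composition factor of $W$. As $g$ runs through $\Gal(F'/F)$, the forms $B_g(x,y)=\langle x(g),y(g)\rangle$ span the space of bilinear forms on $\mathcal S_U\times\mathcal S_U'$.
\end{lemma}

\begin{proof}
The inertia group at $m$ is central in $\Gal(F/\Q)$ and acts on $U$ and $U'$ through nontrivial characters. So $H^1(\Gal(F/\Q),U)$ and $H^1(\Gal(F/\Q),U')$ vanish, and restriction to $G_F$ is injective on $\mathcal S_U$ and $\mathcal S_U'$.

Choose bases $x_1,\dots,x_s$ and $y_1,\dots,y_s$ of these spaces. The map $g\mapsto\bigl((x_i(g))_i,(y_j(g))_j\bigr)$ sends $G_F$ onto a $G_\Q$-stable subgroup of $U^s\oplus U'^s$. The action of complex conjugation splits this subgroup as $A\oplus A'$, with $A\subseteq U^s$ and $A'\subseteq U'^s$.

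The $\F$-span of $A$ is a submodule of $U^s$. If it were proper, the absolute irreducibility of $U$ would yield a nonzero linear combination of the $x_i$ vanishing on $G_F$, which is impossible. Thus $A$ spans $U^s$, and likewise $A'$ spans $U'^s$. By bilinearity, the matrices $(\langle u_i,u_j'\rangle)$ with $u\in A$ and $u'\in A'$ span all $s\times s$ matrices.
\end{proof}

Now let $N$ be as in Theorem \ref{T:sophisticated}, and let $Q$ be the set of primes $q_g$. These split completely in $F$, so $Q\subseteq Z$. Set
\begin{equation*}
 M=M_0\prod_{v\in Q\cup V}v,\qquad P=\prod_{v\in Q\cup V}\F_v^\times/\F_v^{\times p^e},\qquad R=\F[P],
\end{equation*}
and let $\Psi$ be the natural map to $P$. Let $I$ be the augmentation ideal of $R$, so that $I/I^2=P\otimes\F$.

For $q$ in $Z$, choose a decomposition group at $q$ and a Frobenius element $\sigma_q$ in it. For $q=q_g$, we make this choice so that $\sigma_q$ restricts to $g$ on $F'$, and we also choose an element $\tau_q$ of the inertia group that generates its tame quotient. Let $Y_q$ and $X_q$ be the images of $\sigma_q$ and $\tau_q$ in $P\otimes\F$.

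The $X_q$ form a basis of the part of $P\otimes\F$ indexed by $Q$. Hypothesis (ii) says that the projections of the $Y_q$ to the part indexed by $V$ are linearly independent. So the elements $X_q$ $(q\in Q)$ and $Y_q$ $(q\in Z)$ are linearly independent. The graded ring $\bigoplus I^j/I^{j+1}$ is the quotient of the symmetric algebra of $P\otimes\F$ by the $p^e$th powers of the linear forms. Since $p^e>d$, we conclude:
\begin{equation}\label{E:graded}
 \parbox{0.82\textwidth}{A nonzero polynomial in the $X_q$ and $Y_q$, of degree at most $d$ in each variable, has nonzero image in $\bigoplus I^j/I^{j+1}$.}
\end{equation}

Let $U$ be a subquotient of $W$. The complex $\mathbf R\Gamma(G_M,U\otimes R(\Psi))$ is perfect over $R$, and its formation commutes with derived change of coefficient ring \cite{Ne}. By \eqref{E:global} and the vanishing of $H^0(G_M,U)$, it is represented by a complex $R^b\to R^b$ in degrees $1$ and $2$. The determinant $\Theta_U$ of this map is well defined up to a unit, and it generates the Fitting ideal of $H^2$. A short exact sequence of subquotients gives a block triangular matrix, so $\Theta_U$ is multiplicative in $U$. Shapiro's lemma and the Fitting Ideal Property now show that
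\begin{equation}\label{E:product}
 L_M(0,\chi\Psi)=(\text{unit})\cdot\prod_U\Theta_U\quad\text{in }R,
\end{equation}
where $U$ runs through the composition factors of $W$ with multiplicity.

\begin{lemma}\label{L:leading}
Let $U$ be a composition factor of $W$, and set $b=|Q|\dim U$. Then $\Theta_U$ is in $I^b$. Its class modulo $I^{b+1}$ is the image of a nonzero polynomial in the $X_q$ and $Y_q$ with $q\in Q$, homogeneous of degree $\dim U$ in each pair $(X_q,Y_q)$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:forms}, some linear combination of the $B_g$ is nondegenerate. Therefore a nonzero $y$ in $\mathcal S_U'$ has $y(\sigma_q)\neq0$ for some $q$ in $Q$. A class in $H^1(G_M,U')$ that is locally trivial at all primes dividing $M$ lies in $\mathcal S_U'$, and hence is zero. Poitou--Tate duality, \eqref{E:local}, and the vanishing of $H^0(G_M,U')$ give
\begin{equation*}
 H^2(G_M,U)\cong\bigoplus_{q\in Q}H^2(\Q_q,U)\cong U^Q.
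\end{equation*}
By \eqref{E:global}, the space $\mathcal H=H^1(G_M,U)$ also has dimension $b$.

We may thus choose the representing complex to be $R^b\to R^b$ with matrix entries in $I$. Modulo $I^2$, this matrix is the connecting map $\mathcal H\to H^2(G_M,U)\otimes I/I^2$. Up to sign, that map is cup product with $\Psi\in H^1(G_M,P\otimes\F)$.

We compute the cup product locally. For $q$ in $Q$, the local Galois group acts trivially on $U$. Cup product on $H^1(\Q_q,\F_p)$ is a perfect alternating pairing on a plane with coordinates given by evaluation at $\sigma_q$ and $\tau_q$. So, up to a nonzero constant, the class of $\Theta_U$ is the determinant of
\begin{equation*}
 \mathcal H\longrightarrow U^Q,\qquad x\longmapsto\bigl(Y_q\,x(\tau_q)-X_q\,x(\sigma_q)\bigr)_{q\in Q}.
\end{equation*}
This determinant has the stated homogeneity. It remains to show that it is a nonzero polynomial when the $X_q$ and $Y_q$ are regarded as indeterminates.

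Set all $Y_q$ equal to $1$, and let $s=\dim\mathcal S_U$. By \eqref{E:local}, every class in $\mathcal H$ is locally trivial at the primes of $V$. The kernel of $\tau\colon x\mapsto(x(\tau_q))_q$ is therefore $\mathcal S_U$, and its cokernel has dimension $s$. Global reciprocity gives
\begin{equation*}
 \sum_{q\in Q}c_q\langle x(\tau_q),y(\sigma_q)\rangle=0\qquad(x\in\mathcal H,\ y\in\mathcal S_U'),
\end{equation*}
with nonzero constants $c_q$ depending only on the choice of $\tau_q$. Consider the map from $U^Q$ to the dual of $\mathcal S_U'$ sending $(u_q)$ to $y\mapsto\sum c_q\langle u_q,y(\sigma_q)\rangle$. It is surjective by the first paragraph, so it identifies the cokernel of $\tau$ with that dual.

It follows that the part of degree $s$ of our determinant is a nonzero multiple of the determinant of the form $\sum_g c_{q_g}X_{q_g}B_g$ on $\mathcal S_U\times\mathcal S_U'$. By Lemma \ref{L:forms}, this is a nonzero polynomial.
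\end{proof}

\begin{proof}[Proof of Theorem \ref{T:sophisticated}]
Equations \eqref{E:euler} and \eqref{E:product} give
\begin{equation*}
 L_{NM}(0,\chi\Psi)=(\text{unit})\cdot\prod_U\Theta_U\prod_{q\mid N,\ q\nmid M}E_q\bigl(\chi(q)\Psi(q)\bigr)\quad\text{in }R.
\end{equation*}
The Euler factors with $q\notin Z$ are units. For $q$ in $Z\setminus Q$, let $a_q\leq d$ be the multiplicity of $1$ as a root of $E_q(\chi(q)t)\in\F[t]$. The Euler factor at $q$ is a unit times $(\Psi(q)-1)^{a_q}$, and this power has class $Y_q^{a_q}$ in the graded ring.

Multiply these monomials by the polynomials of Lemma \ref{L:leading}. Since $\sum_U\dim U=d$, the result is a nonzero polynomial of degree at most $d$ in each variable. By \eqref{E:graded}, $L_{NM}(0,\chi\Psi)$ is nonzero in $R$. Lemma \ref{L:congruence} shows that $L_{NM}(-n,\phi\Psi)$ is nonzero modulo $p$. It is a multiple of $L_N(-n,\phi\Psi)$ in $\mathcal O[P]$, so $(\phi,\Psi)$ is a witness.
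\end{proof}

\section{Typical conductors}\label{S:typical}

Let $X$ be large, and set $T=\log\log X$. Probabilities refer to an integer $N$ chosen uniformly from $[1,X]$. A given positive integer $b$ divides $N$ with probability at most $1/b$. We use three classical estimates \cite{Te}.
\begin{itemize}
 \item (Tur\'an--Kubilius) If a set of primes up to $X$ has reciprocal sum $\lambda\geq1$, then the number of its members dividing $N$ differs from $\lambda$ by $O(\lambda)$ in mean square.
 \item (Brun--Titchmarsh) The primes $q$ with $M^2<q\leq Y$ in a reduced class modulo $M$ have reciprocal sum $O(\log\log Y/\varphi(M))$.
 \item (Siegel--Walfisz) Let $J_-$ and $J_+$ be the sets of primes $v$ with $\log\log v$ in $(T/5,2T/5]$ and $(3T/5,4T/5]$ respectively. For $M\leq T^2$, the primes of $J_\pm$ in a reduced class modulo $M$ have reciprocal sum $T/(5\varphi(M))+O(T^{-2})$.
\end{itemize}

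The next lemma provides the separation needed in Sections \ref{S:simple} and \ref{S:sophisticated}. Its proof tests relations among small primes against $J_+$, and relations involving a large prime against $J_-$.

\begin{lemma}\label{L:separation}
Suppose $p^e\leq T/(\log T)^3$ and $1\leq h<p$. Set $\nu=T/(5\varphi(p^e))$. Let $\mathcal Z$ be a set of primes such that
\begin{equation}\label{E:hypotheses}
 h\sum_{q\in\mathcal Z,\ q\leq X}\frac1q\leq\frac{\nu\log(p+1)}{20},\qquad
 \sum_{\substack{q\in\mathcal Z\cap(J_-\cup J_+)\\ q\equiv1\ (\mathrm{mod}\ p^e)}}\frac1q\leq\frac{\nu}{10}.
\end{equation}
Let $\mathcal V_\pm$ be the set of primes in $J_\pm\setminus\mathcal Z$ congruent to $1$ modulo $p^e$. Then, except with probability $O(1/\nu)$, the prime factors of $N$ in $\mathcal V_-\cup\mathcal V_+$ separate those in $\mathcal Z$ to height $h$. The implied constant is absolute.
\end{lemma}

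\begin{proof}
Note that $\nu\geq(\log T)^3/5$. The reciprocal sum of each of $\mathcal V_\pm$ lies between $0.9\nu-1$ and $\nu+1$. Set $u=\lceil0.8\nu\rceil$. After discarding an event of probability $O(1/\nu)$, we may assume that $N$ has at least $u$ prime factors in each of $\mathcal V_\pm$, and at most $2T$ prime factors in all.

Call $a=\prod_{q\in\mathcal Z}q^{c_q}>1$ a \emph{candidate} if $0\leq c_q\leq h$ and $a$ has at most $2T$ distinct prime factors, none exceeding $X$. Write $a^*$ for the product of these primes. By \eqref{E:hypotheses},
\begin{equation*}
 1+\sum_a\frac1{a^*}\leq\prod_{q\in\mathcal Z,\ q\leq X}\Bigl(1+\frac hq\Bigr)\leq(p+1)^{\nu/20}.
\end{equation*}
Set $y=\exp\exp(T/2)$. Put $\mathcal V(a)=\mathcal V_+$ if no prime factor of $a$ exceeds $y$, and $\mathcal V(a)=\mathcal V_-$ otherwise.

Consider the pairs $(a,M)$ in which $a$ is a candidate and $M$ is a product of $j\leq u$ distinct primes of $\mathcal V(a)$, modulo each of which $a$ is a $p$th power. Give such a pair the weight $p^j$. Let $\Xi(N)$ be the total weight of the pairs with $a^*M\mid N$. If separation fails, then a single candidate contributes at least $\sum_j\binom ujp^j$, so
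\begin{equation*}
 \Xi(N)\geq(p+1)^u.
\end{equation*}
On the other hand, the mean of $\Xi$ is at most $\sum p^j/(a^*M)$. We estimate this sum in two parts.

First, suppose $\mathcal V(a)=\mathcal V_+$. The primes dividing $M$ split completely in $K=\Q(\mu_{p^e},a^{1/p})$. As $a$ is not a $p$th power and $p$ is odd, this Galois field has degree $p\varphi(p^e)\leq T^2$. It is ramified only at divisors of $pa$, so the standard bound for the different gives
\begin{equation*}
 \log|d_K|\leq[K:\Q]\bigl(\log(pa^*)+\log[K:\Q]\bigr)\leq e^{11T/20}.
\end{equation*}
The Hadamard factorization of $\zeta_K$ gives (see \cite{St})
\begin{equation*}
 -\frac{\zeta_K'}{\zeta_K}(s)\leq\frac1{s-1}+\frac1s+\frac12\log|d_K|\qquad(1<s\leq2).
\end{equation*}
Integrating from $s_0=1+T^{-1}e^{-4T/5}$ to $s_1=1+Te^{-3T/5}$, we find
\begin{equation*}
 \log\zeta_K(s_0)-\log\zeta_K(s_1)\leq T/5+2\log T+O(1).
\end{equation*}
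Every prime ideal contributes positively to the left side. A completely split prime $v$ in $J_+$ contributes at least $[K:\Q](e^{-1/T}-e^{-T})/v$. Summing over these $v$, we get $\sum p/v\leq(1+o(1))\nu$. For each such $a$, therefore,
\begin{equation*}
 \sum_M\frac{p^j}M\leq\prod_v\Bigl(1+\frac pv\Bigr)\leq e^{(1+o(1))\nu}.
\end{equation*}

Next, suppose $\mathcal V(a)=\mathcal V_-$. Write $a=q^ca'$, where $q>y$ is the largest prime factor of $a$ and $q\nmid a'$. We have $M\leq\exp(Te^{2T/5})\leq y^{1/2}$. Fix $M$, $c$ and $a'$. Since $c$ is prime to $p$, the prime $q$ is confined to $\varphi(M)p^{-j}$ classes modulo $M$. By Brun--Titchmarsh, $\sum1/q=O(Tp^{-j})$. The factor $p^{-j}$ cancels the weight. Moreover, there are at most $T$ values of $c$, and $\sum_M1/M\leq e^{\nu+1}$.

Combining the two parts, the mean of $\Xi$ is $O\bigl(T^2(p+1)^{\nu/20}e^{(1+o(1))\nu}\bigr)$. Now $0.75\log(p+1)\geq0.75\log4>1.03$. Markov's inequality shows that $\Xi(N)\geq(p+1)^u$ has probability $O(T^2e^{-\nu/50})$, which is $O(1/\nu)$.
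\end{proof}

We now treat three ranges of $p$: fixed primes, primes up to nearly $T$, and primes up to a power of $T$.

\begin{proposition}\label{P:fixed}
Fix $p$ and $n\geq0$. For almost all $N$, the triple $(N,p,n)$ has a witness.
\end{proposition}

\begin{proof}
Let $m$ be admissible, and let $e$ and $\mathcal Z$ be as in Section \ref{S:sophisticated}. The primes of $\mathcal Z$ up to $X$ have reciprocal sum at most $\bigl(2D'/(m-1)+o(1)\bigr)T$. If $m$ is large enough in terms of $k$ and $p$, then \eqref{E:hypotheses} holds with $h=p-1$ for all large $X$. Almost all $N$ then satisfy hypothesis (ii) of Theorem \ref{T:sophisticated}. Almost all $N$ satisfy hypothesis (i) as well, by Chebotarev's theorem and Tur\'an--Kubilius. So the multiples of $m$ without a witness have density $0$.

The primes $m$ to which this applies have divergent reciprocal sum. The multiples of finitely many of them therefore cover a set of density arbitrarily close to $1$.
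\end{proof}

\begin{proposition}\label{P:medium}
Fix $n\geq1$ and a prime $m>100D$ not dividing $\Delta$. There is a number $p_0$ such that, uniformly for $p_0<p\leq T/(\log T)^3$, the probability that $m\mid N$ and $(N,p,n)$ has no witness is $O(p/T)$.
\end{proposition}

\begin{proof}
Choose $\phi$ modulo $m$ with kernel contained in $\{\pm1\}$ and with $\phi(-1)=(-1)^{n+1}$. The algebraic number $L_m(-n,\phi)$ is nonzero. For large $p$, it is a $p$-unit, and also $p>d$ and $p>m$.

Let $\mathcal Z$ be the set of primes $q\neq m$ with $(\phi(q)q^n)^D\equiv1$. These are the primes in the kernel of the character $(\phi\omega^n)^D$ modulo $mp$, whose order is at least $(p-1)/(nD)$. Take $e=1$ and $h=d$ in Lemma \ref{L:separation}. By Brun--Titchmarsh,
\begin{equation*}
 \sum_{q\in\mathcal Z,\ q\leq X}\frac1q=O\Bigl(\frac{nDT}{p}+\log\log(mp)\Bigr)=O(nD\nu).
\end{equation*}
Thanks to the factor $\log(p+1)$, the first condition in \eqref{E:hypotheses} holds for large $p$. The primes of $\mathcal Z$ congruent to $1$ modulo $p$ satisfy $\phi(q)^D=1$, so they occupy at most $2D$ classes modulo $mp$. The second condition follows from Siegel--Walfisz and $m>100D$. Lemma \ref{L:separation} and Proposition \ref{P:simple} complete the proof.
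\end{proof}

When $p$ is much larger than $T$, a typical $N$ has no prime factor congruent to $1$ modulo $p$. For the remaining primes we use Proposition \ref{P:size} instead. We need a lemma:

\begin{lemma}\label{L:orders}
For a prime $m\geq7$ and $Y\geq m^2$,
\begin{equation*}
 \sum_{q\leq Y,\ q\neq m}\frac1{q\,\ord_m(q)}=O\Bigl(\frac{\log\log m}{\log m}+\frac{\log\log Y}{\sqrt m}\Bigr).
\end{equation*}
\end{lemma}

\begin{proof}
For $q\leq(\log m)^3$, the inequality $\ord_m(q)\geq\log m/\log q$ gives a contribution $O(\log\log m/\log m)$. The same bound holds for the primes $q\leq m^2$ of order at least $\log m$. The remaining primes $q\leq m^2$ exceed $(\log m)^3$ and lie in at most $(\log m)^2$ classes modulo $m$. Each class contributes $O((\log m)^{-3})$. For $q>m^2$, apply Brun--Titchmarsh to each class, and use
\begin{equation}\label{E:orders}
 \sum_{b\in(\Z/m\Z)^\times}\frac1{\ord_m(b)}=\sum_{t\mid m-1}\frac{\varphi(t)}t\leq2\sqrt m.\qedhere
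\end{equation}
\end{proof}

\begin{proposition}\label{P:large}
Fix $n\geq1$ and $B\geq1$. Uniformly for $T/(\log T)^3<p\leq T^B$, the probability that $(N,p,n)$ has no witness tends to $0$ as $X\to\infty$.
\end{proposition}

\begin{proof}
Let $C$ be as in Proposition \ref{P:size}. Set $c=1/(2C)$, and fix a small $c'>0$. Let $\mathcal M$ be the set of primes $m$ in $(T^{c'},T^c]$ with $\gcd(m-1,p-1)\leq m^{1/4}$. For these primes, $p>m^C$, so $p\notin\mathcal P(m)$.

A prime excluded by the condition on the gcd is congruent to $1$ modulo a divisor $t>T^{c'/4}$ of $p-1$. Each such $t$ accounts for a reciprocal sum $O(T^{-c'/4}\log T)$, and $p-1$ has $T^{o(1)}$ divisors. So $\mathcal M$ has reciprocal sum $\log(c/c')+o(1)$. The probability that $N$ has no prime factor in $\mathcal M$ is thus $O(1/\log(c/c'))$.

By \eqref{E:cover} and Markov's inequality, the probability that $N$ has such a factor but no witness is at most
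\begin{equation*}
 6D\sum_{m\in\mathcal M}\frac1m\sum_{\substack{q\leq X,\ q\neq m\\ q^{nD(m-1)}\equiv1\ (\mathrm{mod}\ p)}}\frac1{q\,\ord_m(q)}.
\end{equation*}
By Lemma \ref{L:orders}, the primes $q\leq(mp)^2$ contribute $o(1)$ to the inner sum. The congruence confines $q$ to at most $nDm^{1/4}$ classes modulo $p$. By Brun--Titchmarsh modulo $mp$ and \eqref{E:orders}, the larger primes contribute
\begin{equation*}
 O\Bigl(\frac T{mp}\cdot m^{1/2}\cdot m^{1/4}\Bigr)=O\bigl((\log T)^3\,T^{-c'/4}\bigr)=o(1).
\end{equation*}
Since $c'$ may be taken arbitrarily small, the proposition follows.
\end{proof}

The estimate of Proposition \ref{P:large} is too weak to be summed over $p$. The last step is to show that only boundedly many large primes need to be considered.

\begin{theorem}\label{T:witness}
Let $n\geq1$. For almost all $N$, the triple $(N,p,n)$ has a witness for every odd prime $p$.
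\end{theorem}

\begin{proof}
Call $p$ \emph{bad} for $N$ if $(N,p,n)$ has no witness. Fix $\varepsilon>0$. We show that the probability that $N$ has a bad prime is at most $3\varepsilon+o(1)$.

Let $\mathcal M$ be the set of primes in $(T^3,T^A]$. Fix $A$ so large that $N$ has at least two prime factors in $\mathcal M$, except with probability at most $\varepsilon$. By Lemma \ref{L:orders} with $Y=X$ and Markov's inequality, the probability that some $m\in\mathcal M$ divides $N$ and satisfies
\begin{equation*}
 \sum_{q\mid N,\ q\neq m}\frac1{\ord_m(q)}\geq\frac1{6D}
\end{equation*}
is $o(1)$. Outside these two events, Proposition \ref{P:size} shows that
\begin{equation}\label{E:two}
 \text{every bad prime lies in $\mathcal P(m)$ for two distinct $m\in\mathcal M$ dividing $N$.}
\end{equation}

Let $\rho(p)$ be the sum of $1/m$ over those $m$ in $\mathcal M$ with $p\in\mathcal P(m)$. Each $\mathcal P(m)$ contains at most $3AC$ primes exceeding $T^{1/3}$. Hence $\sum_{p>T^{1/3}}\rho(p)\leq C_1$, for a constant $C_1>0$ independent of $X$. The probability that a given $p$ lies in $\mathcal P(m)$ for two distinct $m\in\mathcal M$ dividing $N$ is at most $\rho(p)^2$. By \eqref{E:two}, the primes $p>T^{1/3}$ with $\rho(p)\leq\varepsilon/C_1$ together account for probability at most $\varepsilon$.

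The other primes $p>T^{1/3}$ form a set $\mathcal E$ that depends on $X$ but not on $N$. It has at most $C_1^2/\varepsilon$ members, none exceeding $T^{AC}$.

Now fix finitely many primes $m>100D$ not dividing $\Delta$ such that one of them divides $N$, except with probability at most $\varepsilon$. Let $p_0$ serve for all of them in Proposition \ref{P:medium}. The remaining primes are accounted for as follows:
\begin{itemize}
 \item The primes $p\leq p_0$ contribute $o(1)$, by Proposition \ref{P:fixed}.
 \item The primes with $p_0<p\leq T^{1/3}$ contribute $O(T^{-1/3})$ in total, by Proposition \ref{P:medium}.
 \item Each of the boundedly many primes in $\mathcal E$ contributes $o(1)$, by Proposition \ref{P:medium} or Proposition \ref{P:large}.\qedhere
\end{itemize}
\end{proof}

We now prove our main results.

\begin{proof}[Proof of Theorems \ref{T:main} and \ref{T:zero}]
Theorem \ref{T:main} follows from Theorem \ref{T:witness}. Part (ii) of Theorem \ref{T:zero} is the case $n=0$ of Proposition \ref{P:fixed}.

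For part (i), let $N$ satisfy the conclusion of Theorem \ref{T:witness} with $n=1$. Let $(\phi,\Psi)$ be a witness for $(N,p,1)$. If $p\nmid N$, the Euler factor $E_p(p\,\phi\Psi(p))$ is congruent to $1$ modulo $p$. So whether or not $p$ divides $N$, Lemma \ref{L:congruence} gives
\begin{equation*}
 L_{p^rN}(0,\phi\omega\Psi)\equiv L_{p^rN}(-1,\phi\Psi)\equiv L_N(-1,\phi\Psi)\not\equiv0\pmod{p\mathcal O[P]}.
\end{equation*}
The left side is an $\mathcal O[P]$-linear combination of the values $\zeta(0;a,p^rN)$. Hence $p$ does not divide $\theta_{p^rN}(0)$.
\end{proof}

\begin{remark}
Statement \eqref{E:two} holds also for $n=0$. Thus, except with probability $\varepsilon+o(1)$, the product of the odd primes dividing $\theta_N(0)$ is at most $(\log\log X)^{AC}$. By Theorem \ref{T:zero} (ii), each of these primes almost always exceeds any given bound. We cannot exclude the primes in between. Propositions \ref{P:medium} and \ref{P:large} use the factor $q^n$ to make vanishing Euler factors rare when $p$ is large, and this is unavailable at $0$.
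\end{remark}

\section{Examples}\label{S:examples}

We write $\chi_t$ for the quadratic character of discriminant $t$. The first two examples show that exceptional conductors do occur.

Let $k=\Q(\sqrt{26})$ and $N=4$. The sum of $\zeta(0;1,4)$ and $\zeta(0;3,4)$ is $0$. Their difference is the product of Dirichlet $L$-values
\begin{equation*}
 L(0,\chi_{-4})\,L(0,\chi_{-104})=\tfrac12\cdot6=3.
\end{equation*}
The two values are $\pm3/2$, so $3$ divides $\theta_4(0)$. Here the common factor comes from a class number, the kind of obstruction handled in Section \ref{S:sophisticated}.

Let $k=\Q(\sqrt{23})$ and $N=4$. The difference is now
\begin{equation*}
 L(0,\chi_{-4})\,L(0,\chi_{-23})\,\bigl(1-\chi_{-23}(2)\bigr)=0.
\end{equation*}
Both values vanish, so every prime divides $\theta_4(0)$. Here an Euler factor is responsible.

Finally, we illustrate Proposition \ref{P:simple}. Let $k=\Q(\sqrt5)$, $p=3$, $n=0$, and $N=7\cdot11\cdot23$. Let $\phi$ have order $10$ modulo $11$. The relative class number of $\Q(\mu_{55})$ is $10$, so $L_{11}(0,\phi)=B_{1,\phi}B_{1,\phi\chi_5}$ is a $3$-unit. Since $23\equiv1\pmod{11}$, the Euler factor at $23$ annihilates the value at every character modulo $11$, and $Z=\{23\}$. However, neither $23$ nor $23^2$ is a cube modulo $7$. The set $V=\{7\}$ therefore separates $Z$ to height $2$, and $3$ does not divide $\theta_{1771}(0)$.

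\end{document}
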